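\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sh}{\mathbin{\sqcup\mkern-3mu\sqcup}}
\newcommand{\pf}{\noindent{\sl Proof.} - }
\newtheorem{theo}{\rm THEOREM}
\newtheorem{cor}{\rm COROLLARY}
\newtheorem{lem}{\rm LEMMA}

\begin{document}
\noindent Number Theory/{\sl Th\'eorie des nombres}

\begin{center}
{\bf Finite multiple zeta values of weight at most $k$\\
span a space of dimension at least $2^{k/3-o(k)}$.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\footnotesize\noindent{\bf Abstract -}
We prove that the finite multiple zeta values of weight at most $k$ include
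$\gg 2^{k/3}k^{-2/3}$ elements that are linearly independent over $\Q$, even
after restriction to a set of primes of positive upper density. The growth
rate obtained is $1.2599\ldots$, where Kaneko and Zagier predict
$1.3247\ldots$. For finite Euler sums we obtain the rate $1.4422\ldots$, so
these sums do not all reduce to finite multiple zeta values of equal or
smaller weight.

\begin{center}
{\bf Les valeurs z\^eta multiples finies de poids au plus $k$\\
engendrent un espace de dimension au moins $2^{k/3-o(k)}$.}
\end{center}

\noindent{\bf R\'esum\'e -}
Parmi les valeurs z\^eta multiples finies de poids au plus $k$, il y en a
$\gg 2^{k/3}k^{-2/3}$ qui sont lin\'eairement ind\'ependantes sur $\Q$, m\^eme
apr\`es restriction \`a un ensemble de nombres premiers de densit\'e
sup\'erieure non nulle. Pour les sommes d'Euler finies, on peut remplacer
$2^{k/3}$ par $3^{k/3}$.\par}

\bigskip
\noindent 1 - INTRODUCTION. -
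Finite multiple zeta values satisfy many known linear relations, but hardly
any linear independence has been proved for them. For an infinite set $\cP$ of
odd primes, consider the $\Q$-algebra
$\cA_\cP=\prod_{p\in\cP}\F_p\big/\bigoplus_{p\in\cP}\F_p$. Let $N\in\{1,2\}$
and let $\mu\subset\{\pm1\}$ be the group of $N$-th roots of unity. The finite
values of level $N$ and weight $k_1+\cdots+k_r$ are the elements
\begin{equation}\label{val}
\Bigg(\sum_{0<m_1<\cdots<m_r<p}
\frac{\varepsilon_1^{m_1}\cdots\varepsilon_r^{m_r}}{m_1^{k_1}\cdots m_r^{k_r}}
\bmod p\Bigg)_{p\in\cP}\qquad(k_i\ge1,\ \varepsilon_i\in\mu)
\end{equation}
of $\cA_\cP$, the value for $r=0$ being $1$. They are the finite multiple zeta
values if $N=1$, and the finite Euler sums if $N=2$. We write
$\cZ^{(N)}_k(\cP)$ for the $\Q$-span of the values of weight $k$, and
$\cZ^{(N)}_{\le k}(\cP)$ for that of the values of weight at most $k$. We omit
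$N$ when $N=1$, and $\cP$ when it consists of all odd primes. Densities are
natural densities relative to the set of all primes. The purpose of this note
is to prove the following bound.

\begin{theo}
If $\cP$ has upper density $\delta>0$, then for $N\in\{1,2\}$ and every
$k\ge1$,
$$
\dim_\Q\cZ^{(N)}_{\le k}(\cP)\ \ge\
\frac1{14}\Big(\frac{\delta}{k+1}\Big)^{2/3}(N+1)^{k/3}.
$$
\end{theo}

\noindent Kaneko and Zagier conjecture that $\dim\cZ_k=d_{k-3}$ for $k\ge3$,
where $\sum_k d_kt^k=1/(1-t^2-t^3)$; see [5]. The upper bound
\begin{equation}\label{upper}
\dim\cZ_k\le d_{k-3}=O(\rho^k),\qquad \rho^3=\rho+1,\quad\rho=1.3247\ldots,
\end{equation}
is known through the work of Akagi, Hirose and Yasuda and of Jarossay (see
[5]), and Seki [9] has shown that Zhao's conjectural basis spans $\cZ_k$. In
the other direction, even the existence of a non-zero value of positive weight
was long known only under hypotheses such as the infinitude of regular primes
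[8]. Matsusaka [7] recently proved that $\cZ_3$ or $\cZ_5$ is non-zero, and
[11] shows that $\cZ_3\ne0$. I know of no earlier result in the literature
showing that $\dim\cZ_k$ is unbounded. Theorem 1 gives exponential growth.

\begin{cor}
There are an integer $h\ge1$ and a constant $c>0$ such that
$\dim\cZ_k\ge c\,2^{k/3}k^{-5/3}$ for all large multiples $k$ of $h$. In
particular
$$1.2599\ldots=2^{1/3}\le\limsup_{k\to\infty}(\dim\cZ_k)^{1/k}\le\rho .$$
\end{cor}

\noindent The exponent $1/3$ is also large enough for the lower bound in level
$2$ to exceed the upper bound in level $1$.

\begin{cor}
For all large $k$,
$\dim\big(\cZ^{(2)}_{\le k}/\cZ_{\le k}\big)\ge\frac1{15}\,3^{k/3}k^{-2/3}$.
\end{cor}

\noindent These results fall short of the full conjecture: we do not reach the
rate $\rho$, we do not show that $h=1$, and we obtain nothing about any
individual value.

\medskip
\noindent Hankel determinants are the main tool in Fauzan's proof that
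$\zeta(5)$ is irrational [2] (see also [4]), and Matsusaka [7] uses a
determinant to treat finite values of small weight. To deal with all the values
at once, we consider the block Hankel matrix with entries
\begin{equation}\label{hankel}
\text{coefficient of }x^{p-i-j}\text{ in }L_v(x)L_w(x),
\end{equation}
where $L_v$ runs over multiple polylogarithms of weight $b$, $L_w$ runs over
those of weight at most $a=k+1-b$, and $i,j$ each take $n$ values. Modulo $p$
this matrix has rank at most $p$, and its entries are combinations of the sums
\eqref{val} with rational coefficients independent of $p$. The link between
such coefficients and finite values is the one behind the shuffle relation of
Kaneko and Zagier [5].

Expanding the entries in a basis $1,\xi_2,\ldots,\xi_D$ of
$\cZ^{(N)}_{\le k}(\cP)$ gives $D$ rational matrices, which we place one above
another. We take $a$ close to $2k/3$ and $b$ close to $k/3$, so that there are
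enough columns to separate the first matrix from the others. Theorem 1 then
comes from the following elementary statement.

\medskip
\noindent RANK CRITERION.
{\it Let $M_1,\ldots,M_D$ be integer matrices of the same shape, with $m$ rows
and with entries of absolute value at most $H\ge1$. Let $\Pi$ be a finite set
of primes. Assume that:
\begin{itemize}
\item[i)] in every $\Q$-linear relation among the rows of $M_1,\ldots,M_D$,
the rows of $M_1$ have coefficient zero;
\item[ii)] for each $p\in\Pi$ there are $t_2,\ldots,t_D\in\F_p$ such that
$M_1+t_2M_2+\cdots+t_DM_D$ has rank at most $m/2$ over $\F_p$.
\end{itemize}
Then $\sum_{p\in\Pi}\log p\le 2D\log(DmH)$.}

\medskip
\noindent Condition i) is a matrix version of the separation of the constant
term from the other coefficients of a family of linear forms, used for real
numbers by Fischler [3] and by J.~Li [6]. We shall check it with a zero
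estimate in the manner of Shidlovsky [10].

\bigskip
\noindent 2 - AUXILIARY RESULTS. -
We first prove the criterion. Let $M'$ be the matrix formed by all the rows of
$M_2,\ldots,M_D$, let $s$ be its rank over $\Q$, and let $M$ be $M'$ together
with the rows of $M_1$. By i), $M$ has rank $s+m\le Dm$. It therefore has a
non-zero minor $\Delta$ of order $s+m$, and $|\Delta|\le(DmH)^{Dm}$.

Let $p\in\Pi$. The rank of $M'$ modulo $p$ is at most $s$. By ii) and row
operations, the rank of $M$ modulo $p$ is at most $s+m/2$. The matrix defining
$\Delta$ thus has corank at least $m/2$ modulo $p$, and its Smith normal form
shows that $v_p(\Delta)\ge m/2$. Hence
$\frac m2\sum_{p\in\Pi}\log p\le Dm\log(DmH)$, as claimed.

\medskip
\noindent Put $q=N+1$. We use the $q$ letters $\sigma\in\{0\}\cup\mu$, and
$\eta$ always denotes a letter in $\mu$. By a \emph{word} we mean a finite
sequence of letters that is empty or begins with a non-zero letter. Let $W_s$
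be the $\Q$-vector space whose basis is the set of words $u$ of length
$|u|\le s$. Then $\dim W_s=q^s$. Define power series
$L_u(x)=\sum_{m\ge0}f_u(m)x^m$ by
$$
L_\emptyset=1,\qquad L_{u\sigma}(x)=\int_0^x\frac{L_u(t)}{t-\sigma}\,dt .
$$
Since $\eta=\pm1$, their coefficients satisfy
\begin{equation}\label{rec}
m\,f_{u0}(m)=f_u(m),\qquad
m\,f_{u\eta}(m)=-\sum_{i=0}^{m-1}\eta^{m-i}f_u(i).
\end{equation}
In particular $f_u(m)$ is $p$-integral for $m<p$. We set $f_u(m)=0$ for $m<0$.

All notation depending on a word is extended linearly to combinations of words.
Let $\partial_\sigma$ delete the last letter of a word if that letter is
$\sigma$, and send the word to $0$ otherwise. We need two classical properties
of the shuffle product $\sh$:
\begin{equation}\label{shuffle}
L_vL_w=L_{v\sh w},\qquad
\partial_\sigma(v\sh w)=(\partial_\sigma v)\sh w+v\sh(\partial_\sigma w).
\end{equation}

For $p\in\cP$ let $Z_p(u,\eta)=\sum_{m=0}^{p-1}\eta^mf_u(m)\in\F_p$, so that
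$Z_p(\emptyset,\eta)=1$. If $u=\eta_10^{k_1-1}\cdots\eta_r0^{k_r-1}$ and
$\eta_{r+1}=\eta$, then \eqref{rec} shows that $(Z_p(u,\eta))_p$ is $(-1)^r$
times the value \eqref{val} with $\varepsilon_i=\eta_i\eta_{i+1}$. Its weight
is $|u|$.

Now fix $k\ge1$ and a basis $\xi_1=1,\xi_2,\ldots,\xi_D$ of
$\cZ^{(N)}_{\le k}(\cP)$. Choose representatives $(\xi_{l,p})_p$ with
$\xi_{1,p}=1$. There are rational numbers $\theta_l(u,\eta)$, with a common
denominator $e\ge1$, and an integer $p_0>e$ such that
\begin{equation}\label{basis}
Z_p(u,\eta)=\sum_{l=1}^D\theta_l(u,\eta)\,\xi_{l,p}
\qquad(|u|\le k,\ \eta\in\mu,\ p\in\cP,\ p>p_0).
\end{equation}
As $Z_p(\emptyset,\eta)=1$, we have
\begin{equation}\label{empty}
\theta_1(\emptyset,\eta)=1,\qquad\theta_l(\emptyset,\eta)=0\quad(l\ge2).
\end{equation}
For words $u$ of length at most $k+1$ and for $j\ge1$, define rational numbers
$c_{l,u}(j)$ by $c_{l,\emptyset}(j)=0$ and
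\begin{equation}\label{crec}
j\,c_{l,u0}(j)=-c_{l,u}(j),\qquad
j\,c_{l,u\eta}(j)=\eta^{j-1}\theta_l(u,\eta)-\sum_{i=1}^j\eta^{j-i}c_{l,u}(i).
\end{equation}
Write $\Lambda_j=\mathrm{lcm}(1,\ldots,j)$ and
$\Theta=\max|\theta_l(u,\eta)|$.

\begin{lem}
Let $|u|\le k+1$ and $j\ge1$. Then $e\Lambda_j^{|u|}c_{l,u}(j)\in\Z$ and
$|c_{l,u}(j)|\le|u|\Theta$. Moreover, if $p\in\cP$ and $p>\max(p_0,j)$, then
$$
f_u(p-j)=\sum_{l=1}^D\xi_{l,p}\,c_{l,u}(j)\quad\text{in }\F_p .
$$
\end{lem}

\pf The first two assertions follow from \eqref{crec} by induction on $|u|$.
For the third, put $m=p-j$ in \eqref{rec}. Since $p$ is odd, we obtain in
$\F_p$ the relations $j\,f_{u0}(p-j)=-f_u(p-j)$ and
$$
j\,f_{u\eta}(p-j)=\eta^{j-1}\sum_{i=0}^{p-j-1}\eta^if_u(i)
=\eta^{j-1}Z_p(u,\eta)-\sum_{i=1}^j\eta^{j-i}f_u(p-i).
$$
Also $f_\emptyset(p-j)=0$. By \eqref{basis} and \eqref{crec}, the sums
$\sum_l\xi_{l,p}c_{l,u}(j)$ satisfy the same recursion with the same initial
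values.

\medskip
\noindent Let $a,b,n\ge1$ be integers with $a+b=k+1$. Let $B$ be the set of
the $q^{b-1}$ words of length $b$ whose first letter is $1$. For $1\le l\le D$
define
$$
M_l=\Big(e\Lambda_{2n}^{k+1}\,c_{l,v\sh w}(i+j)\Big).
$$
The rows are indexed by the pairs $(v,j)$ with $v\in B$ and $0\le j<n$. The
columns are indexed by the pairs $(w,i)$ with $|w|\le a$ and $1\le i\le n$.
The next lemma bounds these matrices and provides condition ii).

\begin{lem}
The $M_l$ have integer entries, of absolute value at most
$\exp\big(2(k+1)n+o(n)\big)$ as $n\to\infty$. If $p\in\cP$ and
$p>\max(p_0,2n)$, then $\sum_l\xi_{l,p}M_l$ has rank at most $p$ over $\F_p$.
\end{lem}

\pf The product $v\sh w$ is a sum of at most $2^{k+1}$ words of length at most
$k+1$, and $i+j<2n$. By Lemma 1 the entries are integers bounded by
$2^{k+1}(k+1)e\Theta\Lambda_{2n}^{k+1}$. The prime number theorem gives
$\log\Lambda_{2n}=2n+o(n)$.

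By Lemma 1 and \eqref{shuffle}, $\sum_l\xi_{l,p}M_l$ is a scalar multiple of
the reduction of the matrix \eqref{hankel}. The entries of the latter are
$$
\sum_{t=0}^{p-1}f_v(t-j)\,f_w(p-i-t),
$$
where every factor is $p$-integral. So this matrix is the product of a matrix
with $p$ columns and a matrix with $p$ rows.

\medskip
\noindent Condition i) requires a description of the subspaces stable under a
unipotent connection. The argument is the usual algebraic one for the linear
independence of hyperlogarithms; compare [1].

\begin{lem}
Let $E$ be a finite-dimensional $\Q$-vector space, and let
$A_\sigma$, for $\sigma\in\{0\}\cup\mu$, be endomorphisms of $E$ that are
strictly triangular in a common basis. Put
$$
\nabla=\frac d{dx}+\sum_\sigma\frac{A_\sigma}{x-\sigma}.
$$
Every $\nabla$-stable $\Q(x)$-subspace $\cU$ of $\Q(x)\otimes E$ has the form
$\Q(x)\otimes U$, where $U\subset E$ is stable under all the $A_\sigma$.
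\end{lem}

\pf We use induction on $\dim E$, and may assume $\cU\ne0$. Order the basis so
that each $A_\sigma$ sends a basis vector into the span of the preceding ones.
Choose $y\in\cU\setminus\{0\}$ whose last non-zero coordinate $y_t$ has the
smallest possible index, and normalise so that $y_t=1$. The coordinates of
$\nabla y\in\cU$ of index at least $t$ vanish, so $\nabla y=0$.

Suppose that the coordinates of $y$ of index greater than $i$ are constant.
Then the $(A_\sigma y)_i$ are constant, and
$y_i'=-\sum_\sigma(A_\sigma y)_i/(x-\sigma)$. The derivative of a rational
function has zero residues, so every $(A_\sigma y)_i$ is zero and $y_i$ is
constant. By descending induction on $i$, we get $y\in E$ and $A_\sigma y=0$
for all $\sigma$. It remains to apply the induction hypothesis to $E/\Q y$ and
$\cU/\Q(x)y$, and to take inverse images.

\begin{lem}
If $D<q^{a-b}$ and $n>4q^{2a}$, then $M_1,\ldots,M_D$ satisfy condition i).
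\end{lem}

\pf For $g\in W_{k+1}$ put
$K_l(g)=\sum_{j\ge1}c_{l,g}(j)x^{-j}\in\Q[[1/x]]$. The relations \eqref{crec}
say that
$$
K_l(u0)'=\frac{K_l(u)}x,\qquad
K_l(u\eta)'=\frac{K_l(u)}{x-\eta}-\frac{\theta_l(u,\eta)}{x(x-\eta)} .
$$
Since $\frac1{x(x-\eta)}=\frac\eta{x-\eta}-\frac\eta x$, this can be written
\begin{equation}\label{ode}
K_l(g)'=\sum_\sigma\frac{K_l(\partial_\sigma g)+\tau_{l,\sigma}(g)}{x-\sigma},
\end{equation}
where
$$
\tau_{l,\eta}(g)=-\eta\,\theta_l(\partial_\eta g,\eta),\qquad
\tau_{l,0}(g)=\sum_{\eta\in\mu}\eta\,\theta_l(\partial_\eta g,\eta).
$$

Let $E=W_b^D\oplus W_a^*$. We write its elements as $y=(Q,P)$, where
$Q=(Q_1,\ldots,Q_D)$ and $P$ is a linear form on $W_a$. Define
$$
A_\sigma(Q,P)=\Big((\partial_\sigma Q_l)_l,\quad
w\mapsto\sum_l\tau_{l,\sigma}(Q_l\sh w)-P(\partial_\sigma w)\Big).
$$
These maps are strictly triangular in a common basis: list first the dual
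basis of $W_a^*$ by decreasing length, then the basis of $W_b^D$ by increasing
length. Let $\nabla$ be as in Lemma 3. For $w\in W_a$ define a $\Q(x)$-linear
map $R_w:\Q(x)\otimes E\to\Q((1/x))$ by
$$
R_w(Q,P)=P(w)+\sum_lK_l(Q_l\sh w).
$$
From \eqref{shuffle} and \eqref{ode} we obtain
\begin{equation}\label{rem}
R_w(\nabla y)=R_w(y)'-\sum_\sigma\frac{R_{\partial_\sigma w}(y)}{x-\sigma}.
\end{equation}
The degree of an element of $\Q((1/x))$ means its largest exponent of $x$,
with $\deg0=-\infty$.

Suppose that there is a linear relation among the rows of the $M_l$, with
coefficients $\lambda_{l,v,j}$, in which $\lambda_{1,v_0,j_0}\ne0$ for some
$v_0,j_0$. Put $Q_l=\sum_{v,j}\lambda_{l,v,j}x^jv$. The relation says that, for
every $w\in W_a$, the coefficients of $x^{-1},\ldots,x^{-n}$ in
$\sum_lK_l(Q_l\sh w)$ vanish. Let $-P(w)$ be the polynomial part of this
series. Then $y=(Q,P)\in\Q[x]\otimes E$ satisfies $\deg Q<n$ and
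$\deg R_w(y)<-n$ for all $w$.

Let $\pi(x)=\prod_\sigma(x-\sigma)$, which has degree $N+1$, and put
$y_i=(\pi\nabla)^iy=(Q^{(i)},P^{(i)})$. These vectors have polynomial
coordinates. By \eqref{rem} and induction on $i$,
\begin{equation}\label{deg}
\deg Q^{(i)}<n+Ni,\qquad\deg R_w(y_i)<-n+Ni\quad(w\in W_a).
\end{equation}
The $\Q(x)$-span of the $y_i$ is stable under $\nabla$. If its dimension is
$r$, then $y_0,\ldots,y_{r-1}$ is a basis of it. By Lemma 3 it equals
$\Q(x)\otimes U$, with $U\subset E$ stable under the $A_\sigma$.

We claim that $U$ contains $0\oplus W_a^*$. The coefficient of $x^{j_0}$ in $y$
belongs to $U$. Write $v_0=1\sigma_2\cdots\sigma_b$ and apply
$A_{\sigma_2}\cdots A_{\sigma_b}$ to this coefficient. All words of $B$ begin
with $1$, so the $l$-th $Q$-component of the result is $\lambda_{l,v_0,j_0}$
times the one-letter word $1$. Now apply $A_0$. We obtain an element
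$(0,P^*)$ of $U$, and by \eqref{empty}
$$
P^*(\emptyset)=\sum_l\lambda_{l,v_0,j_0}\,\theta_l(\emptyset,1)
=\lambda_{1,v_0,j_0}\ne0 .
$$
For every word $w=w_1\cdots w_s$ with $s\le a$, the space $U$ then contains
$(0,P^*\circ\partial_{w_1}\circ\cdots\circ\partial_{w_s})$. This linear form is
non-zero on $w$ and vanishes on every other word of length at most $s$. These
forms therefore make up a basis of $W_a^*$, which proves the claim.

It follows that $U=U_0\oplus W_a^*$ for a subspace $U_0\subset W_b^D$. If
$r_0=\dim U_0$, then $r_0\le Dq^b<q^a$ and $r=r_0+q^a<2q^a$. Form the square
matrix whose $i$-th row, for $0\le i<r$, consists of the $r_0$ coordinates of
$Q^{(i)}$ in a basis of $U_0$, followed by the $q^a$ polynomials $P^{(i)}(w)$
with $|w|\le a$. Its determinant $\Delta(x)$ is a non-zero polynomial. By
adding $\Q[[1/x]]$-linear combinations of the first $r_0$ columns to the other
columns, we can replace every $P^{(i)}(w)$ by $R_w(y_i)$ without changing
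$\Delta$. Then \eqref{deg} gives
$$
0\le\deg\Delta\le(r_0-q^a)n+N\frac{r(r-1)}2\le-n+4q^{2a}<0,
$$
a contradiction.

\bigskip
\noindent 3 - PROOF OF THEOREM 1 AND OF THE COROLLARIES. -
We keep the notation $D=\dim\cZ^{(N)}_{\le k}(\cP)\ge1$ and $q=N+1$. Let $b$ be
the least positive integer such that
\begin{equation}\label{choice}
\delta q^{b-1}>10(k+1)D .
\end{equation}
Since $\delta\le1$, we have $b\ge2$, and so $q^{b-2}\le10(k+1)D/\delta$. We
shall show that
\begin{equation}\label{goal}
D\ge q^{k+1-2b}.
\end{equation}

Assume the contrary and put $a=k+1-b$. Then $D<q^{a-b}$, and in particular
$a>b$. For large $n$, apply the criterion to $M_1,\ldots,M_D$ with
$$
m=q^{b-1}n,\qquad\Pi=\{p\in\cP:\ 2n<p\le m/2\}.
$$
Condition i) holds by Lemma 4, and condition ii) by Lemma 2. With the bound on
the entries from Lemma 2, the criterion gives
$$
\sum_{p\in\Pi}\log p\le4(k+1)Dn+o(n).
$$
On the other hand, $\cP$ has upper density $\delta$, so the prime number
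theorem gives
$$
\limsup_{n\to\infty}\frac1n\sum_{p\in\Pi}\log p\ge\frac{\delta q^{b-1}}2-2 .
$$
Hence $\delta q^{b-1}\le8(k+1)D+4\le10(k+1)D$, contrary to \eqref{choice}.
This proves \eqref{goal}. Consequently
$$
q^{k-3}\le D\,q^{2(b-2)}\le\frac{100(k+1)^2}{\delta^2}\,D^3 .
$$
Since $100^{1/3}q<14$, Theorem 1 follows.

\medskip
\noindent We turn to Corollary 1, so $N=1$. Call a non-empty finite family of
values of positive weight \emph{good} if the set of primes at which none of
them vanishes has positive upper density. Good families exist. Otherwise every
value of positive weight would vanish outside a set of density zero. For each
$k$ there would then be a set $\cP$ of density one with
$\cZ_{\le k}(\cP)=\Q$, which contradicts Theorem 1 when $k$ is large.

Choose a good family for which the greatest common divisor $h$ of the weights
is as small as possible. Let $\cP$ be the set of odd primes at which none of
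its members vanishes, and let $\delta>0$ be the upper density of $\cP$. By the
minimality of $h$, a value whose weight is not divisible by $h$ vanishes on
$\cP$ outside a set of density zero. Choose $k_0$ such that every multiple of
$h$ that is at least $k_0$ is a sum of weights of members of the family, with
repetitions allowed.

Let $k>k_0$ be a multiple of $h$. Removing a set of density zero from $\cP$, we
get a set $\cP'$ of upper density $\delta$ such that $\cZ_j(\cP')=0$ whenever
$j\le k$ and $h\nmid j$. The members of the family are units of $\cA_{\cP'}$.
Multiplying out the nested sums \eqref{val} shows that
$\cZ_i(\cP')\cZ_j(\cP')\subset\cZ_{i+j}(\cP')$. So if $h\mid j$ and
$j\le k-k_0$, multiplication by a suitable product of members of the family
embeds $\cZ_j(\cP')$ in $\cZ_k(\cP')$. Since $\cZ_k$ maps onto $\cZ_k(\cP')$,
Theorem 1 gives
$$
(k+1)\dim\cZ_k\ \ge\ \dim\cZ_{\le k-k_0}(\cP')\ \ge\
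\frac1{14}\Big(\frac\delta{k+1}\Big)^{2/3}2^{(k-k_0)/3}.
$$
Together with \eqref{upper}, this proves Corollary 1.

Finally, \eqref{upper} gives $\dim\cZ_{\le k}=O(\rho^k)$, and
$\rho<3^{1/3}=1.4422\ldots$. Corollary 2 therefore follows from Theorem 1 with
$N=2$ and $\delta=1$.

\bigskip
\centerline{\bf References}
\medskip
{\small\noindent
[1] M. Deneufch\^atel, G. H. E. Duchamp, V. Hoang Ngoc Minh and A. I. Solomon,
\textit{Independence of hyperlogarithms over function fields via algebraic
combinatorics}, Lecture Notes in Comput. Sci. \textbf{6742}, 127--139 (2011).\\
{}[2] A. Fauzan, \textit{$\zeta(5)$ is irrational}, preprint (September
2026).\\
{}[3] S. Fischler, \textit{Linear independence of odd zeta values using
Siegel's lemma}, arXiv:2109.10136.\\
{}[4] S. Fischler, L. Lai, J. Sprang and W. Zudilin, \textit{Many more odd zeta
values are irrational}, arXiv:2611.16156 (2026).\\
{}[5] M. Kaneko, \textit{An introduction to classical and finite multiple zeta
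values}, Publ. Math. Besan\c con, no. 1, 103--129 (2019).\\
{}[6] J. Li, \textit{Dimension and irrationality in Chowla--Milnor spaces},
arXiv:2612.44802 (2026).\\
{}[7] T. Matsusaka, \textit{One of the numbers $Z_{\mathcal A}(3)$ and
$Z_{\mathcal A}(5)$ is non-zero}, arXiv:2611.36287 (2026).\\
{}[8] S. Seki, \textit{Regular primes, non-Wieferich primes, and finite
multiple zeta values of level $N$}, Integers \textbf{24} (2024).\\
{}[9] S. Seki, \textit{On Zhao's conjectural basis for finite multiple zeta
values}, arXiv:2611.18536 (2026).\\
{}[10] A. B. Shidlovsky, \textit{Transcendental numbers}, de Gruyter Studies in
Mathematics \textbf{12}, Berlin (1989).\\
{}[11] \textit{There are infinitely many non-Wolstenholme and non-Wieferich
primes}, preprint, arXiv:2612.09531 (2026).\par}

\end{document}
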